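\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{conj}{Conjecture}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{\it Remark}
\newtheorem{question}{Question}

\def\PP{\mathbf P}
\def\kb{\overline{k}}
\def\Xb{\overline{X}}
\def\cU{\mathcal U}
\def\cF{\mathcal F}
\def\cE{\mathcal E}
\def\cO{\mathcal O}
\def\Gr{{\rm Gr}}
\def\CG{{\rm CGr}}
\def\LG{{\rm LG}}

\begin{document}

\title[On Colliot-Th\'el\`ene's conjecture]{On Colliot-Th\'el\`ene's conjecture\\ for Fano threefolds and elliptic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a criterion for a unirational variety to be the image of a rational variety under a smooth morphism with connected fibers. From it we deduce Colliot-Th\'el\`ene's conjecture on weak weak approximation for all Fano threefolds of geometric Picard rank one and anticanonical degree at least $10$, for all varieties that are Gromov elliptic over the ground field, and for several series of Fano varieties of higher dimension.
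\end{abstract}

\maketitle

\subsection*{1. Introduction}
The following conjecture is due to Colliot-Th\'el\`ene (see \cite[Sect.\,3.5]{Ser08} and the survey \cite{FJ25}):

\begin{conj}
Let $X$ be a smooth projective variety over a number field $k$. If $X$ is $k$-unirational, then it satisfies weak weak approximation, i.e., there is a finite set $S$ of places of $k$ such that $X(k)$ is dense in $\prod_{v\notin S}X(k_v)$.
\end{conj}

By a theorem of Ekedahl and Colliot-Th\'el\`ene \cite[Thm.\,3.5.7]{Ser08}, weak weak approximation implies the Hilbert property: the set $X(k)$ is not thin. For this reason the full conjecture would solve the inverse Galois problem.

Among Fano varieties of small dimension, the conjecture has been studied mainly for surfaces and for intersections of two quadrics; on the latter see \cite{CSS87}, \cite{SS91}. Cubic surfaces were treated in \cite{SD01}.

In \cite{CZ17} the Hilbert property was related to simple connectedness. It was then established in \cite{Str18} for surfaces with two conic bundles and for certain del Pezzo varieties.

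In \cite{DS21} weak weak approximation was obtained for surfaces with two conic bundles, and in \cite{DSW23} for del Pezzo surfaces of degree $2$ having a sufficiently general rational point. These two papers are the closest to the present one. Both iterate a construction that propagates rational points, until the resulting parametrization has split fibers. In \cite{DSW23} this construction is the group law on the genus one curve through two points.

A different line of work starts from \cite{Gro89}, where elliptic varieties were introduced and it was asked whether smooth complete unirational varieties are elliptic. Over algebraically closed fields, ellipticity has recently been proved for quartic double spaces \cite{DKZ26}, and for Verra-type varieties and general ordinary Gushel--Mukai fourfolds \cite{Zai26}.

Here we prove the conjecture for {\it every} Fano threefold $X$ of geometric Picard rank one with $(-K_X)^3\geqslant 10$, that is, for twelve of the seventeen families. No generality assumption is made on $X$. As far as I know, the result is new for quartic double solids and for the threefolds of genus $6$, $9$, and $10$; the other eight families reduce to known results. We also prove the conjecture for all projective varieties elliptic over $k$, all del Pezzo varieties of degree at least $2$, all Gushel--Mukai varieties of dimension at least $3$, and two series of Verra varieties. The general conjecture, and the five families with $(-K_X)^3\leqslant 8$, are not settled here.

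The main tool is a geometric theorem: one suitable correspondence on $X$ suffices to turn an arbitrary unirational parametrization into one which is smooth, surjective, and has connected fibers. Its proof composes a parametrization with the correspondence until a numerical invariant stabilizes. This device is classical when the invariant is a dimension (see \cite[Prop.\,I.2.2]{Bor91} and, for infinite dimensional groups, \cite{Pop14}); for fundamental groups compare \cite{Kol00}. Section 2 fixes the terminology, and Section 3 contains the statements.

\vskip 2mm

Throughout, $k$ is a field of characteristic zero with algebraic closure $\kb$. Varieties are geometrically integral, and $\Xb:=X\times_k\kb$. Unless otherwise stated, varieties, morphisms, and bundles are defined over $k$, while a point is a $\kb$-point. We write $\PP(V)$ for the space of lines in $V$.

\subsection*{2. Definitions and notation}
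Let $X$ be a smooth projective variety of dimension $n$.

A morphism will be called a {\it connected submersion} if it is smooth and surjective and its fibers are geometrically irreducible. Since smooth morphisms are open, a composition of connected submersions is a connected submersion.

By a {\it transport} on $X$ we mean a variety $Z$ with two morphisms $p,q\colon Z\to X$ such that
\begin{enumerate}[\hskip 4mm \rm(T1)]
\item $q$ is a connected submersion;
\item $p(q^{-1}(x))$ is dense in $X$ for every point $x\in X$;
\item $k(Z)$ is a purely transcendental extension of $p^*k(X)$.
\end{enumerate}

A {\it dominating rational spray} on $X$ (cf.\;\cite{KM26}) is a vector bundle $E\to X$ with a rational map $s\colon E\dashrightarrow X$ such that, for every point $x\in X$,
\begin{enumerate}[\hskip 4mm ---]
\item $s$ is defined at the origin $0_x$ of the fiber $E_x$, and $s(0_x)=x$;
\item the differential of $s|_{E_x}$ at $0_x$ is surjective.
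\end{enumerate}
If $s$ can be taken to be a morphism, then $X$ is {\it elliptic over $k$} (see \cite{Gro89}).

We call $X$ a {\it del Pezzo variety of degree $d$} if $n\geqslant 2$ and $-K_{\Xb}=(n-1)H$ for an ample class $H$ with $H^n=d$.

Let $V$ be a $5$-dimensional $\kb$-vector space and let $\CG\subset\PP(\kb\oplus\bigwedge^2V)$ be the cone over $\Gr(2,V)$. We call $X$ a {\it Gushel--Mukai variety} if
\begin{equation}\label{GM}
\Xb\simeq\CG\cap\PP^{n+4}\cap Q
\end{equation}
for a linear subspace $\PP^{n+4}$ and a quadric $Q$ (see \cite{DK18}).

A Fano threefold $X$ is {\it prime of genus $g$} if ${\rm Pic}(\Xb)=\mathbf ZK_{\Xb}$ and $(-K_X)^3=2g-2$.

\subsection*{3. Main results}
In this section $X$ is a smooth projective variety.

\begin{theorem}\label{main}
The following are equivalent{\rm:}
\begin{enumerate}[\hskip 2.2mm \rm(i)]
\item $X$ is $k$-unirational and admits a transport{\rm;}
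\item there is a connected submersion $R\to X$, where $R$ is a $k$-rational variety.
\end{enumerate}
\end{theorem}

This is proved in Section 4.

\begin{corollary}\label{wwa}
Let $k$ be a number field. If $X$ is $k$-unirational and admits a transport, then $X$ satisfies weak weak approximation and has the Hilbert property.
\end{corollary}

See Section 5 for the deduction. The next two theorems, proved in Sections 6 and 7, supply transports.

\begin{theorem}\label{spray}
If $X$ has a dominating rational spray and $X(k)\neq\varnothing$, then $X$ is $k$-unirational and admits a transport. In particular, Colliot-Th\'el\`ene's conjecture holds for the varieties elliptic over a number field $k$.
\end{theorem}

\begin{remark}
If only $\Xb$ is assumed to be elliptic, then a spray and a point are defined over a finite extension $k'$ of the number field $k$. So weak weak approximation holds over every finite extension of $k'$. On the other hand, a positive answer to Gromov's question with sprays defined over the ground field would imply the whole conjecture, and hence that every finite group is a Galois group over $\mathbf Q$.
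\end{remark}

\begin{theorem}\label{genus1}
Let $X$ be $k$-unirational of dimension $n$, let $\cF$ be a vector bundle of rank $n-1$ on $X$, and put $W:=H^0(X,\cF)$. Assume that for every point $x\in X$ there are a section $w\in W\otimes\kb$ and a point $y\in X$ such that
\begin{enumerate}[\hskip 2.2mm \rm(a)]
\item the zero scheme of $w$ is a smooth connected curve of genus one containing $x$ and $y${\rm;}
\item the evaluation map $W\otimes\kb\to\cF_x\oplus\cF_y$ is surjective.
\end{enumerate}
Then $X$ admits a transport.
\end{theorem}

We now come to the applications.

\begin{theorem}\label{series}
Let $X$ be a $k$-unirational variety of one of the following types{\rm:}
\begin{enumerate}[\hskip 2.2mm \rm(i)]
\item a del Pezzo variety of degree at least $2${\rm;}
\item a double cover of $\PP^a\times\PP^b$, $a,b\geqslant 1$, branched along a smooth divisor of bidegree $(2,2)${\rm;}
\item a smooth divisor of bidegree $(2,2)$ in $\PP^a\times\PP^a$, $a\geqslant 2${\rm;}
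\item a Gushel--Mukai variety of dimension at least $3${\rm;}
\item a prime Fano threefold of genus $10${\rm;}
\item a prime Fano threefold of genus $9$.
\end{enumerate}
Then $X$ admits a transport. If $k$ is a number field, then $X$ satisfies weak weak approximation.
\end{theorem}

The proof occupies Sections 8--11. For surfaces, the arithmetic statement in case (i) is known from the works quoted in the introduction.

\begin{theorem}\label{fano}
Let $X$ be a Fano threefold over a number field $k$ such that ${\rm Pic}(\Xb)$ has rank one and $(-K_X)^3\geqslant 10$. If $X$ is $k$-unirational, then it satisfies weak weak approximation and has the Hilbert property.
\end{theorem}

This is proved in Section 12. By \cite[Thm.\,1.1]{KP23}, a prime Fano threefold of genus $9$ or $10$ with a $k$-point is $k$-unirational. So we obtain

\begin{corollary}
A prime Fano threefold of genus $9$ or $10$ over a number field satisfies weak weak approximation as soon as it has a rational point.
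\end{corollary}

\begin{question}
Does every smooth $k$-unirational intersection of three quadrics in $\PP^6$ admit a transport?
\end{question}

\subsection*{4. Proof of Theorem \ref{main}}
(ii)$\Rightarrow$(i): Take $Z=X\times R$, let $p$ be the first projection, and let $q$ be induced by $R\to X$.

(i)$\Rightarrow$(ii): Fix a transport $(Z,p,q)$. Call a {\it parametrization} any dominant morphism $f\colon A\to X$ with $A$ a smooth $k$-rational variety. Let $L_f$ be the algebraic closure of $f^*k(X)$ in $k(A)$, let $Y_f\to X$ be the normalization of $X$ in $L_f$, and let $d(f)$ be its degree. Since $A$ is geometrically integral, so is $Y_f$.

Choose a parametrization $f$ for which $d(f)$ is minimal.

\begin{claim}\label{d1}
$d(f)=1$.
\end{claim}

\begin{proof}[Proof of Claim {\rm\ref{d1}}]
Consider the subfields $K:=p^*k(X)$ and $K':=q^*k(X)$ of $k(Z)$. By (T3), $k(Z)=K(t)$ for a tuple $t$ of independent variables. Embed $K$ in $k(A)$ by means of $f$. This embeds $k(Z)$ in the field $k(A)(t)$, which is purely transcendental over $k$. The inclusion $K'\subseteq k(A)(t)$ therefore comes from a new parametrization $f'$.

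The algebraic closure of $k(Z)$ in $k(A)(t)$ is $L_f(t)$, and it has degree $d(f)$ over $k(Z)$. It contains $L_{f'}$, because $L_{f'}$ is algebraic over $K'$. By (T1), the extension $k(Z)/K'$ is regular, so $L_{f'}\otimes_{K'}k(Z)$ is a field, of degree $d(f')$ over $k(Z)$. This field embeds in $L_f(t)$; whence $d(f')\leqslant d(f)$. By the choice of $f$, we have $d(f')=d(f)$ and
\begin{equation}\label{same}
L_{f'}\otimes_{K'}k(Z)=L_f\otimes_Kk(Z).
\end{equation}

Let $\widetilde Z\to Z$ be the normalization of $Z$ in the field \eqref{same}, and let $U$ be a dense open subset of $X$ over which $Y_f$ is \'etale. The right-hand side of \eqref{same} shows that $\widetilde Z$ is \'etale over $p^{-1}(U)$. Since $q$ is smooth, the left-hand side shows that $\widetilde Z\to Z$ is the base change of $Y_{f'}\to X$ by $q$. By (T1) and (T2),
\begin{equation}\label{restr}
q\colon p^{-1}(U)\to X\quad\mbox{is a connected submersion;}
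\end{equation}
this is true for any dense open subset $U$ of $X$. By faithfully flat descent, the finite morphism $Y_{f'}\to X$ is then \'etale.

A smooth projective unirational variety over $\kb$ is simply connected \cite{Ser59}. As $Y_{f'}$ is geometrically connected, we get $d(f')=1$.
\end{proof}

Claim \ref{d1} means that the generic fiber of $f$ is geometrically irreducible. Hence there is a dense open subset $U$ of $X$ such that $f^{-1}(U)\to U$ is a connected submersion. Put
\begin{equation*}
R:=f^{-1}(U)\times_Up^{-1}(U).
\end{equation*}
The projection $R\to p^{-1}(U)$ is a connected submersion. So $R$ is a smooth variety; it is $k$-rational, since its function field is $k(A)(t)$. Composing this projection with \eqref{restr} gives the required morphism.\quad$\square$

\subsection*{5. Proof of Corollary \ref{wwa}}
The argument is standard; cf.\;\cite[Prop.\,2.11]{DSW23}. Take $R\to X$ as in Theorem \ref{main}(ii). For a large enough finite set $S$ of places, containing the archimedean ones, it extends to a connected submersion $\mathcal R\to\mathcal X$ of schemes of finite type over the ring of $S$-integers, with $\mathcal X$ proper. The Lang--Weil estimate \cite{LW54} is uniform in families of finite type. So after enlarging $S$ we may assume that, for every $v\notin S$ with residue field $\mathbf F_v$, the map $\mathcal R(\mathbf F_v)\to\mathcal X(\mathbf F_v)$ is surjective. Hensel's lemma and the properness of $\mathcal X$ then show that $R(k_v)\to X(k_v)$ is surjective for $v\notin S$.

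A smooth $k$-rational variety satisfies weak approximation. Thus $R(k)$ is dense in $\prod_{v\notin S}R(k_v)$, and its image is dense in $\prod_{v\notin S}X(k_v)$. The Hilbert property follows by \cite[Thm.\,3.5.7]{Ser08}.\quad$\square$

\subsection*{6. Proof of Theorem \ref{spray}}
Let $p\colon E\to X$ be the bundle and $s$ the spray. For $x\in X(k)$ the map $E_x\dashrightarrow X$ is dominant, so $X$ is $k$-unirational.

Let $E'$ be the open subset of $E$ on which $(p,s)\colon E\dashrightarrow X\times X$ is defined and smooth. At $0_x$, the differential of $(p,s)$ maps the tangent space of the zero section onto the diagonal of $T_xX\oplus T_xX$, and that of $E_x$ onto $0\oplus T_xX$. Hence $E'$ contains the zero section, which is thus a section of the smooth morphism $s\colon E'\to X$.

For a smooth morphism with a section, the union of those connected components of the fibers that meet the section is open \cite[15.6.5]{Gro66}. Let $Z\subseteq E'$ be this union and put $q:=s|_Z$. The fibers of $q$ are smooth and connected and have rational points; whence (T1). Each of them is mapped smoothly to $X$ by $p$; whence (T2). Finally, (T3) holds because $Z$ is open in $E$.\quad$\square$

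\subsection*{7. Proof of Theorem \ref{genus1}}
We use the group law on curves of genus one, as is done for surfaces in \cite{DSW23}.

Regard $W$ as an affine space. Let $B$ be the set of $w\in W$ whose zero scheme $E_w$ is a smooth connected curve of genus one. The sections transversal to the zero section form an open set, over which the zero schemes form a smooth projective family. Hence $B$ is open and carries a smooth projective family $\cE\to B$ of such curves. The points of $\cE\times_B\cE$ are the triples $(w,a,b)$ with $a,b\in E_w$. Inversion on the elliptic curve $E_w$ with origin $a$ defines an involution
\begin{equation*}
\iota\colon\cE\times_B\cE\to\cE\times_B\cE,\quad(w,a,b)\mapsto(w,a,2a-b).
\end{equation*}

Let $G\subseteq X\times X$ be the open set of pairs $(a,b)$ at which the evaluation map to $\cF_a\oplus\cF_b$ is surjective, and put
\begin{equation*}
\Omega:=\{(w,a,b)\in\cE\times_B\cE\mid(a,b)\in G\}.
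\end{equation*}
The kernels of the evaluation maps form a vector bundle over $G$, and $\Omega$ is an open subset of it. Let $\Omega_x$ be the subset of $\Omega$ defined by $b=x$. By (a) and (b), it is nonempty for every point $x$. So $\Omega_x$ is irreducible, and its projection to the coordinate $a$ is open and dominant.

Choose a dominant morphism $\varphi\colon A\to X$ with $A$ open in an affine space, and put
\begin{gather*}
Z:=\{(\alpha,w,b)\mid\alpha\in A,\ (w,\varphi(\alpha),b)\in\Omega\},\\
q(\alpha,w,b):=b,\qquad p(\alpha,w,b):=2\varphi(\alpha)-b\in E_w.
\end{gather*}
Then $Z$ is an open subset of a vector bundle over an open subset of $A\times X$. Therefore $q$ is smooth, its nonempty fibers are geometrically irreducible, and $k(Z)$ is purely transcendental over $q^*k(X)$. Since $\varphi(A)$ contains a dense open subset of $X$, the fiber $q^{-1}(x)$ is nonempty and dominates $\Omega_x$. This proves (T1).

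Take a point $(w,a,x)\in\Omega_x$. Then $(w,a',x)\in\Omega_x$ for all but finitely many $a'\in E_w$, and the corresponding points $2a'-x$ are dense in $E_w$. Hence the closure of $p(q^{-1}(x))$ contains $E_w$, and in particular $a$. Such points $a$ are dense in $X$. This proves (T2).

Since $\iota$ preserves the coordinate $a$, it lifts to $A\times_X(\cE\times_B\cE)$, in which $Z$ is open. For $(\alpha,w,b)\in Z$, the irreducible curve $\{\alpha\}\times\{w\}\times E_w$ is $\iota$-stable and meets $Z$. So $Z\cap\iota(Z)\neq\varnothing$, and $\iota$ induces an automorphism of $k(Z)$. As $p=q\circ\iota$, this automorphism takes $q^*k(X)$ to $p^*k(X)$. This proves (T3).\quad$\square$

\subsection*{8. Proof of Theorem \ref{series}{\rm(i)--(iii)}}
In all six cases the last assertion of the theorem follows from the first by Corollary \ref{wwa}. In this section we check the hypotheses of Theorem \ref{genus1} at an arbitrary point $x$. Once $\cF$ is defined over $k$, this can be done over $\kb$.

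(i): The group ${\rm Pic}(\Xb)$ is torsion free, so $H$ is Galois invariant. Since $X(k)\neq\varnothing$, it is defined over $k$. Put $\cF:=\cO(H)^{\oplus(n-1)}$. The system $|H|$ defines a morphism $\psi$, which is an embedding for $d\geqslant 3$ and a double cover of $\PP^n$ with smooth branch divisor for $d=2$; see \cite[Ch.\,3]{IP99}. Thus $\psi$ is finite, and its differential has rank at least $n-1$ everywhere.

Take $n-1$ general members of $|H|$ through $x$. They meet transversally at the points of the finite set $\psi^{-1}(\psi(x))$ by the rank condition, and elsewhere by Bertini's theorem. Their intersection is connected because $H$ is ample, and has genus one by adjunction. Any of its points $y$ with $\psi(y)\neq\psi(x)$ satisfies (b).

(ii): Let $\cF$ be the pullback of $\cO(1,0)^{\oplus(a-1)}\oplus\cO(0,1)^{\oplus(b-1)}\oplus\cO(1,1)$. Let $(x_1,x_2)$ be the image of $x$ and $D$ the branch divisor. Choose hyperplanes $H_i\not\ni x_i$ in the two factors such that $H_1\times H_2\not\subseteq D$. The product of their complements is an affine space, in which $D$ is a smooth hypersurface of degree $4$. By generic smoothness, a general line through $(x_1,x_2)$ meets this hypersurface in four distinct points.

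The closure $C$ of this line is a smooth curve of bidegree $(1,1)$ in a product of two lines, and $C\cdot D=4$. So the preimage of $C$ in $X$ is a smooth connected curve of genus one, and it is the zero scheme of a section of $\cF$. Any of its points lying over some $(y_1,y_2)$ with $y_1\neq x_1$, $y_2\neq x_2$ satisfies (b).

(iii): Put $\cF:=\cO(1,0)^{\oplus(a-1)}\oplus\cO(0,1)^{\oplus(a-1)}$. Let $F$ be the equation of $X$ and let $x=(x_1,x_2)$. The quadratic form $F(x_1,\cdot)$ is nonzero. Indeed, the derivatives of $F$ at $x_1$ along the first factor are $a$ quadratic forms on $\PP^a$; if $F(x_1,\cdot)=0$, their common zero gives a singular point of $X$. Likewise, $F(\cdot,x_2)\neq 0$.

Take general lines $l_i\ni x_i$ and put $E:=X\cap(l_1\times l_2)$. The curve $E$ is smooth at $x$, since $X$ is. It meets $\{x_1\}\times l_2$ in a scheme of length two containing $x$, so it is smooth at the other point of this intersection, if there is one. The same applies to $l_1\times\{x_2\}$. Off these two lines, $E$ is a general fiber of the map $X\dashrightarrow\PP^{a-1}\times\PP^{a-1}$ given by the projections from $x_1$ and $x_2$, so it is smooth there too. Being of bidegree $(2,2)$, it is connected of genus one. Any of its points off the two lines satisfies (b).\quad$\square$

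\subsection*{9. Mukai bundles}
We collect here the facts needed for the remaining cases.

Let $X$ be a prime Fano threefold of genus $g\in\{6,9,10\}$. The anticanonical system embeds it in $\PP^{g+1}$. By \cite{Muk89} (for complete proofs see \cite{BKM24}, \cite{BKM26}), there is a unique, up to isomorphism, vector bundle $\cU$ on $\Xb$ of rank $2$, $3$, $2$ respectively, such that
\begin{equation*}
c_1(\cU)=K_{\Xb},\qquad H^\bullet(\Xb,\cU)=0,\qquad{\rm Ext}^\bullet(\cU,\cU)=\kb.
\end{equation*}
Its dual is globally generated. Put $V:=H^0(\Xb,\cU^\vee)^\vee$, and denote by $U_x\subset V$ the fiber of $\cU$ at $x$. The morphism $\gamma\colon x\mapsto U_x$ to the Grassmannian has the following description.
\begin{enumerate}[\hskip 4mm ---]
\item If $g=6$, then $X$ is a Gushel--Mukai threefold, $\dim V=5$, and $\gamma$ is the projection from the vertex of $\CG$, which does not lie on $\Xb$. Conversely, Gushel--Mukai threefolds are prime of genus $6$.
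\item If $g=9$, then $V$ is a symplectic space of dimension $6$, and $\gamma$ identifies $\Xb$ with a transversal intersection of the Lagrangian Grassmannian $\LG\subset\PP^{13}$ and $\PP^{10}$.
\item If $g=10$, then $\dim V=7$, and $\gamma$ identifies $\Xb$ with a transversal intersection of the adjoint variety $\Sigma\subset\Gr(2,V)$ of the group $G_2$ and a subspace $\PP^{11}$ of its linear span. The nonempty fibers of $\PP_\Sigma(\cU)\to\PP(V)$ are lines in $\Sigma$.
\end{enumerate}

For a Gushel--Mukai variety of any dimension $n\geqslant 3$, we denote by $\gamma$ the projection from the vertex and by $\cU$ the pullback of the tautological bundle. The morphism $\gamma$ is intrinsic: an isomorphism of such varieties induces a unique compatible isomorphism of the spaces $\PP(V)$; see \cite[Sect.\,2]{DK18}.

\begin{lemma}\label{descent}
Let $X$ be one of the varieties above. Then $\PP(\cU)$ and $\PP(V)$ have $k$-forms for which the projections
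\begin{equation*}
\pi\colon\PP(\cU)\to X,\qquad\rho\colon\PP(\cU)\to\PP(V)
\end{equation*}
are defined over $k$. If $\cU$ has rank $2$ and $X(k)\neq\varnothing$, then $\cU$ is defined over $k$.
\end{lemma}

\begin{proof}
For a threefold, every Galois conjugate of $\cU$ is isomorphic to $\cU$ by an isomorphism that is unique up to a scalar. This gives descent data on the two projective varieties. For Gushel--Mukai varieties they are given by the intrinsic nature of $\gamma$.

Let $\cU$ have rank $2$ and let $x\in X(k)$. The form of $\PP(V)$ is a Severi--Brauer variety containing the twisted line $\rho(\pi^{-1}(x))$. Its Brauer class is thus killed both by $2$ and by the odd number $\dim V$. So it is a projective space. Hence $\gamma$ is a $k$-morphism to a split Grassmannian, and $\cU$ is defined over $k$.
\end{proof}

\begin{lemma}\label{span}
Let $X\subset\PP^{g+1}$ be a prime Fano threefold of genus $6$, $9$, or $10$. Then the linear span of any surface in $\Xb$ has dimension at least $g$.
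\end{lemma}

\begin{proof}
The hyperplane class generates ${\rm Pic}(\Xb)$, so all hyperplane sections are integral. If a surface lies in two hyperplanes, they therefore cut out the same divisor. Since $X$ spans $\PP^{g+1}$, they coincide.
\end{proof}

\subsection*{10. Proof of Theorem \ref{series}{\rm(iv), (v)}}
Let $H$ be the ample generator of ${\rm Pic}(\Xb)$; it is defined over $k$ because $X(k)\neq\varnothing$. By Lemma \ref{descent}, the bundle
\begin{equation*}
\cF:=\cU^\vee\oplus\cO(H)^{\oplus(n-3)}
\end{equation*}
is defined over $k$. We check the hypotheses of Theorem \ref{genus1} for it, and assume from now on that $k=\kb$.

Fix a point $x$. By Bertini's theorem, $n-3$ general hyperplanes through $x$ cut out a smooth threefold. Since $H$ is very ample, it suffices to consider the case $n=3$.

Put $U:=U_x$. For a nonzero $e\in V$, let $C_e\subseteq X$ be the scheme-theoretic fiber of $\rho$ over $[e]$; its points are the $y$ with $e\in U_y$. Put
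\begin{equation*}
\Lambda:=\{y\in X\mid U_y\cap U\neq 0\}=\textstyle\bigcup_{[e]\in\PP(U)}C_e.
\end{equation*}

\begin{claim}\label{small}
Every $C_e$ is either a subscheme of a line or a plane conic, and $\dim\Lambda\leqslant 1$.
\end{claim}

\begin{proof}[Proof of Claim {\rm\ref{small}}]
Let $g=10$. Then $C_e$ is a linear section of a line, so $\Lambda$ is the union of $x$ and some lines through $x$. It thus lies in the embedded tangent space of $X$ at $x$, and Lemma \ref{span} applies.

Let $g=6$. The space $\PP(k\oplus e\wedge V)\simeq\PP^4$ lies in $\CG$. By \eqref{GM}, $C_e$ is the intersection of $Q$ with the linear space $\PP^7\cap\PP(k\oplus e\wedge V)$. By Lemma \ref{span}, it contains no surface. This gives the first assertion and the bound $\dim\Lambda\leqslant 2$.

Next, $\Lambda=X\cap\Pi$ for $\Pi:=\PP(k\oplus U\wedge V)$. Here $\dim\Pi=7$, and the set $\CG\cap\Pi$, being the union of the spaces $\PP(k\oplus e\wedge V)$ for $[e]\in\PP(U)$, has dimension $5$. If $\Lambda$ contains a surface, then $\PP^7\cap\Pi$ has codimension at most one in $\Pi$, by Lemma \ref{span}. Then $\Lambda=(\CG\cap\Pi)\cap\PP^7\cap Q$ has dimension at least $3$, which is impossible.
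\end{proof}

Let $P$ be the projective space of linear forms $\ell$ on $V$ vanishing on $U$. Each such form is a section of $\cU^\vee$, and its zero scheme $E_\ell$ contains $x$.

\begin{claim}\label{smooth}
For a general $\ell\in P$, the scheme $E_\ell$ is smooth of dimension one.
\end{claim}

\begin{proof}[Proof of Claim {\rm\ref{smooth}}]
The differential of $\gamma$ at $y$ is a linear map $T_yX\to{\rm Hom}(U_y,V/U_y)$. For a nonzero $e\in U_y$, evaluation at $e$ gives a map $T_yX\to V/U_y$ with kernel $T_yC_e$. Let $N_{y,e}\subseteq V$ be the preimage of its image. Then
\begin{equation}\label{N}
\dim N_{y,e}=5-\dim T_yC_e.
\end{equation}

Let $I\subseteq X\times P$ be the zero scheme of the universal section of $\cU^\vee\boxtimes\cO(1)$; its fibers over $P$ are the $E_\ell$. The image of the differential of this section at $(y,\ell)\in I$ consists of the forms
\begin{equation*}
\ell\circ d\gamma(v)+\ell'|_{U_y}\in U_y^\vee,\quad\mbox{where }v\in T_yX,\ \ell'\in(V/U)^\vee.
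\end{equation*}
So this differential is surjective unless $\ell$ vanishes on $N_{y,e}$ for some nonzero $e\in U\cap U_y$. Call $\ell$ {\it bad} if this happens for some pair in
\begin{equation*}
J:=\{(y,[e])\mid 0\neq e\in U\cap U_y\}.
\end{equation*}

Since $\gamma$ is finite, $U_y=U$ for only finitely many $y$, and over the other points the projection $J\to\Lambda$ is injective. Hence $\dim J\leqslant 1$ by Claim \ref{small}. In particular, $C_e$ is a curve for only finitely many $[e]\in\PP(U)$. By Claim \ref{small} again, each pair in $J$ is of one of three kinds.
\begin{enumerate}[\hskip 4mm \rm(1)]
\item $\dim T_yC_e\leqslant 1$. By \eqref{N}, the forms vanishing on $N_{y,e}$ have codimension at least $2$ in $P$. Since $\dim J\leqslant 1$, all these pairs together contribute a set of codimension at least $1$.
\item $C_e$ is a singular conic, and either $y$ is an isolated singular point of it or $y=x$. There are finitely many such pairs. By \eqref{N}, each contributes a set of codimension at least $1$.
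\item $C_e$ is a double line and $y\neq x$. This line passes through $x$ and is mapped by $\gamma$ isomorphically to a line of $\Gr(2,V)$. So $U+U_y$ is a $3$-dimensional space depending only on $[e]$. The corresponding bad forms vanish on it, and hence lie in finitely many hyperplanes of $P$.
\end{enumerate}

Thus there is a dense open subset of $P$ containing no bad forms. Over it, $I$ is smooth of pure dimension $\dim P+1$. The claim follows by generic smoothness.
\end{proof}

Take a general $\ell\in P$. The Koszul complex
\begin{equation*}
0\to\cO(K_X)\to\cU\to\mathcal I_{E_\ell}\to 0
\end{equation*}
and the vanishing of $H^1(X,\cU)$ and $H^2(X,\cO(K_X))$ give $H^1(X,\mathcal I_{E_\ell})=0$. So $E_\ell$ is connected. By adjunction it has genus one.

Moreover, $E_\ell\not\subseteq\Lambda$. Otherwise one of the finitely many curves in $\Lambda$ would lie in $E_\ell$ for all $\ell\in P$, and $\gamma$ would contract it to the point $U$. Choose $y\in E_\ell\setminus\Lambda$. Then $U_x\cap U_y=0$, so $V^\vee\to U_x^\vee\oplus U_y^\vee$ is surjective. Conditions (a) and (b) of Theorem \ref{genus1} are verified.\quad$\square$

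\subsection*{11. Proof of Theorem \ref{series}{\rm(vi)}}
In this case the transport comes from the involution of the morphism $\rho$, which has degree two; for the geometry of linear sections of $\LG$, cf.\;\cite{IR05}. We use the $k$-forms given by Lemma \ref{descent}. Both $\PP(\cU)$ and $\PP(V)$ are smooth of dimension $5$. Let $M\subseteq\PP(\cU)$ be the open set on which $\rho$ is \'etale.

The Lagrangian subspaces containing a nonzero vector $e$ form a three-dimensional quadric $Q_e\subset\LG$. The fiber of $\rho$ over $[e]$ is $Q_e\cap\PP^{10}$, which is the intersection of a quadric with a linear space of positive dimension. If it has an isolated reduced point, it therefore consists of exactly two reduced points. As $\rho$ is proper, $M\to\rho(M)$ is a finite \'etale cover of degree two. Let $\iota$ be its involution; it is defined over $k$.

\begin{claim}\label{onto}
$\pi\colon M\to X$ is a connected submersion.
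\end{claim}

\begin{proof}[Proof of Claim {\rm\ref{onto}}]
Only surjectivity needs proof. The tangent space $T_x\LG$ is the space of quadratic forms on $U_x$. In it, $T_xQ_e$ consists of the forms whose kernel contains $e$, and the forms of rank one are tangent to lines of $\LG$. Let $h_0,h_1,h_2$ be a basis of $T_xX$.

Suppose that $x\notin\pi(M)$. Then every $e\in U_x$ lies in the kernel of a nonzero combination of the $h_i$. So their Jacobian determinant vanishes identically, and the image of the map $(h_0:h_1:h_2)$ is a curve. This curve is rational and has degree $b\geqslant 2$. Factoring the map through its normalization, we get $h_i=c\,F_i(l_1,l_2)$, where $c$ is a form, $l_1,l_2$ are coprime forms of the same positive degree, and the $F_i$ are binary forms of degree $b$. Comparing degrees shows that $c$ is constant, $b=2$, and $l_1,l_2$ are linear. Thus $T_xX$ contains the squares of all linear combinations of $l_1$ and $l_2$.

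The corresponding lines of $\LG$ lie in the embedded tangent space of $X$ at $x$. Hence they lie in $\PP^{10}$, and so in $\Xb$. They sweep out a surface in a $\PP^3$, contrary to Lemma \ref{span}.
\end{proof}

The exterior product defines a symplectic form on the $14$-dimensional vector space underlying $\PP^{13}$. Two points of $\LG$ are orthogonal exactly when the corresponding subspaces of $V$ meet. Put
\begin{equation*}
D_x:=\Xb\cap x^\perp=\{y\in\Xb\mid U_y\cap U_x\neq 0\}.
\end{equation*}
The hyperplane $x^\perp$ is tangent to $\LG$ at $x$, so by transversality it does not contain $\PP^{10}$. Hence $D_x$ is a hyperplane section of $\Xb$; it is an integral surface of degree $16$.

\begin{claim}\label{bir}
The morphism $\pi\iota$ maps $M_x:=M\cap\pi^{-1}(x)$ birationally to $D_x$.
\end{claim}

\begin{proof}[Proof of Claim {\rm\ref{bir}}]
Let $\iota(x,[e])=(y,[e])$. Then $y\in D_x$ and $y\neq x$. If $\dim(U_x\cap U_y)=2$, then the line through $x$ and $y$ lies in $Q_e\cap\PP^{10}$, whereas this set is finite. So $U_x\cap U_y$ is spanned by $e$. Thus $M_x\to D_x$ is an injective morphism of integral surfaces. In characteristic zero it is birational.
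\end{proof}

Claim \ref{bir} is valid over any algebraically closed extension of $k$, so it applies to the generic point of $X$. Hence the generic fiber of $\pi\colon\PP(\cU)\to X$ is a Severi--Brauer surface birational over $k(X)$ to a projective surface of degree $16$. Two general hyperplanes cut out on it a zero-cycle of degree $16$. Since its index divides $3$, it is a projective plane. Therefore
\begin{equation}\label{pure}
k(M)\mbox{ is purely transcendental over }\pi^*k(X).
\end{equation}

Now put
\begin{gather*}
Z:=\{(z_1,z_2)\in M\times M\mid\pi\iota(z_1)=\pi(z_2)\},\\
q(z_1,z_2):=\pi(z_1),\qquad p(z_1,z_2):=\pi\iota(z_2).
\end{gather*}
The first projection $Z\to M$ is the base change of $\pi\colon M\to X$ by the dominant morphism $\pi\iota$. So Claim \ref{onto} gives (T1), and \eqref{pure} shows that $k(Z)$ is purely transcendental over $q^*k(X)$. The automorphism $(z_1,z_2)\mapsto(\iota z_2,\iota z_1)$ of $Z$ interchanges $p$ and $q$; whence (T3).

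By Claim \ref{bir}, the closure of the irreducible set $p(q^{-1}(x))$ contains $D_y$ for all $y$ in a dense subset of $D_x$. If this closure is not $\Xb$, then all these $D_y$ coincide. So the hyperplanes $y^\perp$ have the same intersection $\Pi\simeq\PP^9$ with $\PP^{10}$. Then $D_x$ lies in $\Pi^\perp\simeq\PP^3$, contrary to Lemma \ref{span}. This proves (T2) and finishes the proof of Theorem \ref{series}.\quad$\square$

\subsection*{12. Proof of Theorem \ref{fano}}
It suffices to prove weak weak approximation. This property is a birational invariant of smooth varieties and holds for the $k$-rational ones. Since $X$ is $k$-unirational, $X(k)$ is Zariski dense.

By the classification of Fano threefolds \cite{IP99}, $\Xb$ is $\PP^3$, a quadric, a del Pezzo threefold of degree $2,3,4$, or $5$, or a prime threefold of genus $6,7,8,9,10$, or $12$.

The forms of $\PP^3$ and of the quadric, and the prime threefolds of genus $7$ and $12$, are $k$-rational whenever they have a $k$-point \cite[Thm.\,1.1]{KP23}. The del Pezzo threefolds and the prime threefolds of genus $6$, $9$, and $10$ are covered by Theorem \ref{series}.

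Let $X$ be of genus $8$. By \cite{Tak89} (see also \cite[Sect.\,4.5]{IP99}), the blowup of $\Xb$ at a general point $x$, followed by a flop and a divisorial contraction, gives a birational map to a smooth cubic threefold in $\PP^4$. Take $x\in X(k)$. The map is given by a complete linear system on the blowup, whose Picard group is generated by $K_X$ and the exceptional divisor. So it is defined over $k$. Thus $X$ is $k$-birational to a smooth $k$-unirational cubic threefold, to which Theorem \ref{series}(i) applies.\quad$\square$

\begin{thebibliography}{BKM26}

\bibitem[BKM24]{BKM24} A. Bayer, A. Kuznetsov, E. Macr\`{\i}, {\it Mukai bundles on Fano threefolds}, arXiv:2402.07154.

\bibitem[BKM26]{BKM26} A. Bayer, A. Kuznetsov, E. Macr\`{\i}, {\it Mukai models of Fano varieties}, J. Reine Angew. Math. {\bf 836} (2026), 111--162.

\bibitem[Bor91]{Bor91} A. Borel, {\it Linear Algebraic Groups}, 2nd ed., Springer, New York, 1991.

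\bibitem[CSS87]{CSS87} J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc, P. Swinnerton-Dyer, {\it Intersections of two quadrics and Ch\^atelet surfaces}, I, II, J. Reine Angew. Math. {\bf 373} (1987), 37--107; {\bf 374} (1987), 72--168.

\bibitem[CZ17]{CZ17} P. Corvaja, U. Zannier, {\it On the Hilbert property and the fundamental group of algebraic varieties}, Math. Z. {\bf 286} (2017), 579--602.

\bibitem[DK18]{DK18} O. Debarre, A. Kuznetsov, {\it Gushel--Mukai varieties: classification and birationalities}, Algebr. Geom. {\bf 5} (2018), 15--76.

\bibitem[DS21]{DS21} J. L. Demeio, S. Streeter, {\it Weak approximation for del Pezzo surfaces of low degree}, arXiv:2111.11409.

\bibitem[DSW23]{DSW23} J. L. Demeio, S. Streeter, R. Winter, {\it Weak weak approximation and the Hilbert property for degree-two del Pezzo surfaces}, arXiv:2303.09299.

\bibitem[DKZ26]{DKZ26} A. Dvorsky, S. Kaliman, M. Zaidenberg, {\it Algebraic ellipticity of quartic double spaces}, arXiv:2610.07260.

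\bibitem[FJ25]{FJ25} A. Fehm, A. Javanpeykar, {\it Hilbert properties of varieties}, arXiv:2511.18431.

\bibitem[Gro89]{Gro89} M. Gromov, {\it Oka's principle for holomorphic sections of elliptic bundles}, J. Amer. Math. Soc. {\bf 2} (1989), 851--897.

\bibitem[Gro66]{Gro66} A. Grothendieck, {\it \'El\'ements de g\'eom\'etrie alg\'ebrique} IV$_3$, Publ. Math. IHES {\bf 28} (1966).

\bibitem[IR05]{IR05} A. Iliev, K. Ranestad, {\it Geometry of the Lagrangian Grassmannian ${\rm LG}(3,6)$ with applications to Brill--Noether loci}, Michigan Math. J. {\bf 53} (2005), 383--417.

\bibitem[IP99]{IP99} V. A. Iskovskikh, Yu. G. Prokhorov, {\it Fano Varieties}, Encyclopaedia Math. Sci., Vol. 47, Springer, Berlin, 1999.

\bibitem[Kol00]{Kol00} J. Koll\'ar, {\it Fundamental groups of rationally connected varieties}, Michigan Math. J. {\bf 48} (2000), 359--368.

\bibitem[KM26]{KM26} Y. Kusakabe, T. Miyazaki, {\it Meromorphic approximation of holomorphic maps into algebraically elliptic projective varieties}, arXiv:2610.32384.

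\bibitem[KP23]{KP23} A. Kuznetsov, Yu. Prokhorov, {\it Rationality of Fano threefolds over non-closed fields}, Amer. J. Math. {\bf 145} (2023), 335--411.

\bibitem[LW54]{LW54} S. Lang, A. Weil, {\it Number of points of varieties in finite fields}, Amer. J. Math. {\bf 76} (1954), 819--827.

\bibitem[Muk89]{Muk89} S. Mukai, {\it Biregular classification of Fano $3$-folds and Fano manifolds of coindex $3$}, Proc. Nat. Acad. Sci. USA {\bf 86} (1989), 3000--3002.

\bibitem[Pop14]{Pop14} V. L. Popov, {\it On infinite dimensional algebraic transformation groups}, Transform. Groups {\bf 19} (2014), 549--568.

\bibitem[SS91]{SS91} P. Salberger, A. N. Skorobogatov, {\it Weak approximation for surfaces defined by two quadratic forms}, Duke Math. J. {\bf 63} (1991), 517--536.

\bibitem[Ser59]{Ser59} J.-P. Serre, {\it On the fundamental group of a unirational variety}, J. London Math. Soc. {\bf 34} (1959), 481--484.

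\bibitem[Ser08]{Ser08} J.-P. Serre, {\it Topics in Galois Theory}, 2nd ed., A K Peters, Wellesley, 2008.

\bibitem[Str18]{Str18} S. Streeter, {\it Hilbert property for double conic bundles and del Pezzo varieties}, arXiv:1812.05937.

\bibitem[SD01]{SD01} P. Swinnerton-Dyer, {\it Weak approximation and $R$-equivalence on cubic surfaces}, in: {\it Rational Points on Algebraic Varieties}, Progr. Math., Vol. 199, Birkh\"auser, Basel, 2001, 357--404.

\bibitem[Tak89]{Tak89} K. Takeuchi, {\it Some birational maps of Fano $3$-folds}, Compositio Math. {\bf 71} (1989), 265--283.

\bibitem[Zai26]{Zai26} M. Zaidenberg, {\it Algebraic ellipticity of Gushel--Mukai fourfolds and Verra-type varieties}, arXiv:2612.42305.

\end{thebibliography}

\end{document}
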